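# Horospherical invariant measures without transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the horospherical invariant ergodic Radon measures on the recurrence locus of $\Gamma\backslash G$ for every Zariski dense discrete subgroup $\Gamma$ of a semisimple group whose limit set is neither a product nor a union of parabolic fibres. No regularity, antipodality or hyperbolicity is assumed. We also extend the classification of Choi and Kim from hypertransverse to all transverse groups, and the directional rigidity theorem of Landesberg, Lee, Lindenstrauss and Oh to all semisimple groups.

## 1. Results

Let $G$ be the identity component of a semisimple real algebraic group without compact factors. Throughout, $\Gamma<G$ is Zariski dense and discrete. Fix a Cartan decomposition $G=K\exp(\mathfrak a^+)K$, with Cartan projection $\kappa$, simple roots $\Delta$, and minimal parabolic subgroup $P=MAN$.

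For $\emptyset\ne\theta\subset\Delta$, let $\mathcal F_\theta=G/P_\theta$, where $P_\Delta=P$. The limit set $\Lambda_\theta$ is the unique $\Gamma$-minimal subset of $\mathcal F_\theta$. Put $\mathfrak a_\theta=\bigcap_{\alpha\notin\theta}\ker\alpha$. Let $\kappa_\theta$ and $\sigma:G\times\mathcal F_\theta\to\mathfrak a_\theta$ be the orthogonal projections to $\mathfrak a_\theta$ of $\kappa$ and of the Iwasawa cocycle. We omit the index when $\theta=\Delta$.

The space of horospheres is
$$\mathcal H_\theta=\mathcal F_\theta\times\mathfrak a_\theta,\qquad g(\xi,u)=(g\xi,u+\sigma(g,\xi)).$$
For $\psi\in\mathfrak a_\theta^*$, a probability measure $\nu$ on $\mathcal F_\theta$ is *$\psi$-conformal* if $\nu(\gamma E)=\int_Ee^{-\psi(\sigma(\gamma,\eta))}d\nu(\eta)$ for all $\gamma\in\Gamma$ and Borel $E$. It is of *divergence type* if also $\sum_{\gamma\in\Gamma} e^{-\psi(\kappa_\theta(\gamma))}=\infty$. Its *Burger–Roblin measure* is the $\Gamma$-invariant measure
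$$d\mu_\nu=e^{\psi(u)}d\nu(\xi)\,du.$$
Invariant Radon measures on $\mathcal H=G/NM$ correspond to $NM$-invariant Radon measures on $\Gamma\backslash G$. Write $m^{BR}_\nu$ for the one corresponding to $\mu_\nu$.

A point $\xi\in\mathcal F_\theta$ is *conical* if there are $\gamma_n\in\Gamma$, $v_n\in\mathfrak a^+$ and bounded sequences $c_n,q_n\in G$ with
$$\gamma_n=c_n\exp(v_n)q_n^{-1},\qquad c_nP_\theta=\xi,\qquad \min_{\alpha\in\theta}\alpha(v_n)\to\infty. \tag{1}$$
Let $\Lambda^c_\theta$ be the set of conical points. The *recurrence locus* is $\mathcal R=\{\Gamma g:gP\in\Lambda^c\}$. Equivalently, $x\in\mathcal R$ if $x\exp(v_n)$ is bounded for some sequence with $\min_{\alpha\in\Delta}\alpha(v_n)\to\infty$. It lies in $\mathcal E=\{\Gamma g:gP\in\Lambda\}$, which is a finite disjoint union of $P^\circ$-minimal sets, permuted transitively by $M$.

A Radon measure *on* a subset means a nonzero Radon measure on the ambient space for which that subset is conull.

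### Previous results

In rank one, the classification on $\mathcal R$ is due to Burger, Roblin and Winter [Bu, Ro, Wi]. In higher rank, ergodicity of Burger–Roblin measures was proved by Lee and Oh [LO] for Borel Anosov groups and by Kim [Ki] for hypertransverse groups.

Recall that $\Gamma$ is *$\theta$-transverse* if $\min_{\alpha\in\theta}\alpha(\kappa(\gamma))\to\infty$ as $\gamma\to\infty$ in $\Gamma$, and distinct points of $\Lambda_{\theta\cup\mathrm i\theta}$ are transverse. Here $\mathrm i$ is the opposition involution. It is *hypertransverse* if it also acts properly by isometries on a proper geodesic Gromov hyperbolic space, with limit set equivariantly homeomorphic to $\Lambda_\theta$.

Choi and Kim classified the invariant measures on $\mathcal R$ for transverse subgroups of products of rank one groups [CK1]. Their sequel [CK2] is the strongest classification I know. It shows that, for $\theta$-hypertransverse $\Gamma$ in any $G$, the ergodic invariant Radon measures on $\Lambda^c_\theta\times\mathfrak a_\theta$ are the multiples of the divergence-type measures $\mu_\nu$.

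For general $\Gamma$ and $v\in\operatorname{int}\mathfrak a^+$, there is a result on the smaller set
$$\mathcal R_v=\{x:\ x\exp(t_nv)\text{ is bounded for some }t_n\to+\infty\}.$$
If $G$ is a product of rank one groups, every $N$-invariant ergodic Radon measure on $\mathcal R_v$ is $P^\circ$-quasi-invariant [LLLO]. The restriction on $G$ comes from the Besicovitch covering property.

### New results

Call $\Lambda\subset\mathcal F$ *reducible* if $\operatorname{rank}G\ge2$ and one of the following holds:

- **(a)** $\Lambda=\Lambda_1\times\Lambda_2$, for a splitting $\mathcal F=\mathcal F_1\times\mathcal F_2$ given by a nontrivial partition of the simple factors of $G$;
- **(b)** $\Lambda$ is a union of fibres of $G/P\to G/Q$, for a parabolic subgroup $Q$ with $P\subsetneq Q\subseteq G$.

Otherwise call it *irreducible*.

**Theorem A.** *Let $\Gamma<G$ be any Zariski dense discrete subgroup with irreducible limit set. Up to scalars:*

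1. *the $NM$-invariant ergodic Radon measures on $\mathcal R$ are exactly the $m^{BR}_\nu$, with $\nu$ a divergence-type conformal measure on $\mathcal F$;*
2. *the $N$-invariant ergodic Radon measures on $\mathcal R$ are exactly the restrictions of these measures to the $P^\circ$-minimal sets.*

*For $G=\mathrm{SL}_3(\mathbb R)$, these conclusions hold whenever $\Lambda\ne\mathcal F$.*

**Theorem B.** *Let $\Gamma<G$ be any Zariski dense $\theta$-transverse subgroup. Up to scalars, the $\Gamma$-invariant ergodic Radon measures on $\Lambda_\theta^c\times\mathfrak a_\theta$ are exactly the $\mu_\nu$, with $\nu$ a divergence-type conformal measure on $\mathcal F_\theta$.*

**Theorem C.** *Let $\Gamma<G$ be any Zariski dense discrete subgroup and let $v\in\operatorname{int}\mathfrak a^+$. Every $N$-invariant ergodic Radon measure on $\mathcal R_v$ is a multiple of the restriction of some $m_\nu^{BR}$, with $\nu$ of divergence type, to a $P^\circ$-minimal set.*

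For transverse groups, our notions of conical point and divergence type agree with those of [CK2]; see [CZZ, KOW].

A reducible limit set contains distinct non-transverse flags. So Theorem A contains the classifications on $\mathcal R$ in [CK1, CK2]. It also covers:

- every Zariski dense discrete subgroup of a product of rank one groups whose limit set is not a product;
- every Zariski dense discrete subgroup of a simple group whose limit set contains no smooth arc.

**A non-transverse example.** Let $\Gamma<\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb C)$ be a closed surface group that is Fuchsian in the first factor and is the fibre group of a fibred hyperbolic 3-manifold in the second. Then $\Lambda$ is the graph of the Cannon–Thurston map $S^1\to S^2$, so it is irreducible. That map is not injective, so $\Gamma$ is not $\Delta$-transverse. Lebesgue measure on $S^1$ lifts to a divergence-type conformal measure on $\Lambda$, so the list in Theorem A is nonempty.

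For general groups with reducible limit set, the classification on all of $\mathcal R$ is not settled here.

### Method

We show that north–south dynamics near a single pair of limit points gives a Vitali-type covering lemma (§3), and that this lemma implies the classification (§§4–5). We then prove that such a pair exists unless $\Lambda$ is reducible (§6).

The idea of moving points by conjugates $\gamma g\gamma^{-1}$ at recurrence times comes from [LL, CK1]. Section 4 ends with an extremality argument in the style of Choquet and Deny. The second moment argument in §5 is classical in rank one; see [Ro]. Section 6 is in the spirit of the rigidity theorems of Kleiner–Leeb and Quint [KL, Q].

## 2. Preliminaries

In §§2–5 we fix $\theta$ and drop it from $P_\theta,N_\theta,\mathcal F_\theta,\Lambda_\theta,\mathcal H_\theta$. Write $P=LN$ and $P^-=LN^-$ for the opposite parabolic subgroups. Let $\Lambda^-$ be the limit set in $\mathcal F^-=G/P^-$. The *transverse pairs* are the pairs $(gP,gP^-)$. Give $\mathcal F$ a $K$-invariant Riemannian metric.

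Put
$$r(g)=\min_{\alpha\in\theta}\alpha(\kappa(g)),\qquad |g|=\log\det\big(\operatorname{Ad}(\exp\kappa(g))|_{\mathfrak n}\big)\ge0.$$
The number $|g|$ is a linear function of $\kappa_\theta(g)$.

A loxodromic element $\varphi$ has an attracting point $\varphi^+\in\mathcal F$ and a repelling point $\varphi^-\in\mathcal F^-$. We use the following facts. The first three are due to Benoist [Be1, Be2].

- **(F1)** The $\Gamma$-translates of any open set meeting $\Lambda$ cover $\mathcal F$. Nonempty open subsets of $\Lambda$ are Zariski dense. The same holds for $\Lambda^-$.
- **(F2)** The pairs $(\varphi^+,\varphi^-)$, for loxodromic $\varphi\in\Gamma$, are dense in $\Lambda\times\Lambda^-$.
- **(F3)** The corresponding Jordan projections $\sigma(\varphi,\varphi^+)$ generate a dense subgroup of $\mathfrak a_\theta$.
- **(F4)** For every $r_0$ there is a finite set $F_1\subset\Gamma$ such that each $g\in G$ satisfies $r(gf)\ge r_0$ for some $f\in F_1$.

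Fact (F4) is a weak form of the Abels–Margulis–Soifer theorem, and has the following short proof. If it fails, there are $g_n$ such that, for each $f\in\Gamma$, eventually $r(g_nf)<r_0$. In the Tits representation $\rho_\alpha$, which is irreducible and proximal, the ratio of the top two singular values is $e^{\alpha\circ\kappa}$. Along a subsequence, $\rho_\alpha(g_n)/\|\rho_\alpha(g_n)\|\to T_\alpha\neq0$. By Zariski density, some loxodromic $\varphi\in\Gamma$ has its attracting line outside $\ker T_\alpha$ for every $\alpha$. Then $T_\alpha\rho_\alpha(\varphi^j)$ tends projectively to a rank one map, so $f=\varphi^j$ gives a contradiction for large $j$.

The contraction of $N^-$ by $\exp\mathfrak a^+$ gives one more standard fact.

- **(F5)** Let $g_n=c_n\exp(v_n)q_n^{-1}$, with $c_n\to c$, $q_n\to q$, $v_n\in\mathfrak a^+$ and $\min_{\alpha\in\theta}\alpha(v_n)\to\infty$. Then $g_n\to cP$ and $\|dg_n\|\to0$, locally uniformly on the points transverse to $qP^-$. Likewise $g_n^{-1}\to qP^-$ on the points transverse to $cP$. In particular, if $g_n\in\Gamma$, then $cP\in\Lambda$ and $qP^-\in\Lambda^-$.

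### Shadows

Let $N_R^-=\exp\{X\in\mathfrak n^-:\|X\|\le R\}$, for a $K$-invariant norm on $\mathfrak g$. For $\zeta=kP^-$ with $k\in K$, define
$$D_R(\zeta)=kN_R^-P\subset\mathcal F,\qquad b(kyP,\zeta)=\sigma(y,eP)\quad(y\in N^-).$$
These do not depend on the choice of $k$, and $b$ is continuous on transverse pairs. The sets $\{(\eta,\zeta):\eta\in D_R(\zeta)\}$ are compact, and every compact set of transverse pairs lies in one of them.

For each $\gamma\in\Gamma$ fix a Cartan decomposition $\gamma=k_\gamma a_\gamma l_\gamma$. Define
$$\zeta_\gamma=l_\gamma^{-1}P^-,\qquad S_R(\gamma)=\gamma D_R(\zeta_\gamma).$$
We have $\gamma l_\gamma^{-1}y=k_\gamma(a_\gamma ya_\gamma^{-1})a_\gamma$ and $\|\operatorname{Ad}(a_\gamma)|_{\mathfrak n^-}\|=e^{-r(\gamma)}$. Hence, for $\eta\in D_R(\zeta_\gamma)$,
$$\sigma(\gamma,\eta)=\kappa_\theta(\gamma)-b(\eta,\zeta_\gamma)+O_R(e^{-r(\gamma)}), \tag{2}$$
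$$\operatorname{diam}S_R(\gamma)\ll_Re^{-r(\gamma)},\qquad\|d_\eta\gamma\|\asymp_Re^{-r(\gamma)},\qquad|\det d_\eta\gamma|\asymp_Re^{-|\gamma|}. \tag{3}$$

For $\Sigma\subset\Gamma$, put
$$\operatorname{Con}_R(\Sigma)=\bigcap_{n}\ \bigcup_{\gamma\in\Sigma,\ r(\gamma)\ge n}S_R(\gamma).$$

**Lemma 1.** *If (1) holds, then $\xi\in\operatorname{Con}_R(\{\gamma_n\})$ for some $R$. Moreover, $\Lambda^c=\bigcup_R\operatorname{Con}_R(\Gamma)\subset\Lambda$.*

*Proof.* In (1), $\kappa(\gamma_n)-v_n$ is bounded, so $r(\gamma_n)\to\infty$. Pass to a subsequence along which $c_n,q_n,k_{\gamma_n},l_{\gamma_n}$ converge, with $q_n\to q$. Applying (F5) to both decompositions of $\gamma_n$ gives $\zeta_{\gamma_n}\to qP^-$. Also $\gamma_n^{-1}\xi\to qP$. The limit pair is transverse, which proves the first assertion.

Conversely, suppose $\xi=\gamma l_\gamma^{-1}yP$ with $y\in N_R^-$. Put $c=k_\gamma a_\gamma ya_\gamma^{-1}$ and $q=l_\gamma^{-1}y$. Then
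$$\gamma=ca_\gamma q^{-1},\qquad c,q\in KN_R^-,\qquad cP=\xi,\qquad qP^-=\zeta_\gamma. \tag{4}$$
So $\operatorname{Con}_R(\Gamma)\subset\Lambda^c$. Finally, $\Lambda^c\subset\Lambda$ by (F5). ∎

## 3. A covering lemma

A *window* is an open set $U\times V\subset\mathcal F\times\mathcal F^-$ that meets $\Lambda\times\Lambda^-$ and whose closure consists of transverse pairs. A pair $(h,\eta)\in\Gamma\times U$ is a *return* if $h\eta\in U$ and $hV\cap V\neq\emptyset$.

**Definition.** A window is *north–south* if every return $(h,\eta)$, with $h$ outside some finite set, satisfies
$$\|d_\eta h\|\le\tfrac12\quad\text{or}\quad\|(d_\eta h)^{-1}\|\le\tfrac12. \tag{5}$$

We treat two settings at once.

- **Setting I.** $U\times V$ is a north–south window, and $\Sigma=\Gamma$.
- **Setting II.** $\theta=\Delta$, the window is arbitrary, and $\Sigma=\{\gamma:\operatorname{dist}(\kappa(\gamma),\mathbb R_+v)\le C_0\}$ for some $v\in\operatorname{int}\mathfrak a^+$ and $C_0>0$.

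Unless stated otherwise, the statements of §§3–5 hold in both. Write $\operatorname{Con}_R=\operatorname{Con}_R(\Sigma)$.

In both settings there is $C$ such that
$$\#\{\gamma\in\Gamma:|\gamma|\le T\}\le Ce^{CT}. \tag{6}$$
Indeed, $G$ acts on $\mathcal F\times\mathcal F^-$ through the product $G'$ of its adjoint simple factors that meet $\theta$. The quantity $|g|$ is comparable to displacement in the symmetric space of $G'$. By volume growth, it suffices to show that $\Gamma\to G'$ is proper. This is clear if $\theta=\Delta$. In Setting I, suppose distinct $\gamma_n$ converge in $G'$. For a fixed large $n_0$, infinitely many elements $\gamma_{n_0}^{-1}\gamma_n$ are then close to the identity of $G'$, contradicting (5).

Choose an open set $V_0$ meeting $\Lambda^-$, with $\overline{V_0}\subset V$. By (F1), there is a finite $F\subset\Gamma$ with $FV_0=\mathcal F^-$. For each $\gamma$ choose $s_\gamma\in F$ with $\zeta_\gamma\in s_\gamma V_0$. Define
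$$\hat\gamma=\gamma s_\gamma,\qquad I(\gamma)=\hat\gamma U.$$
We call $I(\gamma)$ the *core* of $\gamma$. By compactness there is $R_0$ with $s_\gamma U\subset D_{R_0}(\zeta_\gamma)$ for all $\gamma$. Thus $I(\gamma)\subset S_{R_0}(\gamma)$. From now on, $R\ge R_0$.

**Lemma 2.** *For each $R$ there are $R'\ge R$ and $r_0$ with the following property. Let $\gamma,\gamma'\in\Sigma$ satisfy $r(\gamma)\ge r_0$ and $|\gamma|\le|\gamma'|$, and let $\xi\in I(\gamma)\cap I(\gamma')$. Then $(\hat\gamma^{-1}\hat\gamma',\hat\gamma'^{-1}\xi)$ is a return, and*
$$S_R(\gamma')\subset S_{R'}(\gamma).$$

*Proof.* Write $\gamma=caq^{-1}$ and $\gamma'=c'a'q'^{-1}$ as in (4), with $c,q,c',q'\in KN^-_{R_0}$. Since $cP=c'P$, we have $c^{-1}c'=n_0\ell_0$, with $n_0\in N$ and $\ell_0\in L$ in fixed compact sets. Hence
$$\gamma^{-1}\gamma'=q\,n\,\ell\,q'^{-1},\qquad n=a^{-1}n_0a,\qquad\ell=a^{-1}\ell_0a'\in L. \tag{7}$$
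The element $n$ is uniformly close to $e$ when $r_0$ is large.

By (7), the point $\gamma^{-1}\gamma'\zeta_{\gamma'}=qnP^-$ is close to $qP^-=\zeta_\gamma\in s_\gamma V_0$. For large $r_0$ it therefore lies in $s_\gamma V$. So $h=\hat\gamma^{-1}\hat\gamma'$ sends $s_{\gamma'}^{-1}\zeta_{\gamma'}\in V$ into $V$. It also sends $\eta=\hat\gamma'^{-1}\xi\in U$ into $U$. Thus $(h,\eta)$ is a return.

Let $\mathsf A=\operatorname{Ad}(\ell)|_{\mathfrak n^-}$. By (7), $d_\eta h$ is obtained from $\mathsf A$ by composing on both sides with uniformly bi-Lipschitz linear maps. In Setting I, (5) shows that $\min(\|\mathsf A\|,\|\mathsf A^{-1}\|)$ is uniformly bounded; the finitely many exceptional $h$ only affect the constant. The same holds in Setting II, since there $L=MA$ and $\ell$ is within bounded distance of $\exp(\mathbb Rv)$.

Also $|\det\mathsf A|\asymp e^{|\gamma|-|\gamma'|}\le1$, and $\|\mathsf A\|\le|\det\mathsf A|\,\|\mathsf A^{-1}\|^{\dim\mathfrak n-1}$. So in all cases $\|\mathsf A\|\le C_1$, for a uniform constant $C_1$.

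There is $R_1$, depending only on $R$ and $R_0$, with $D_R(\zeta_{\gamma'})\subset q'N^-_{R_1}P$. For $r_0$ large and a suitable $R'$, we obtain
$$\gamma^{-1}S_R(\gamma')\subset qnN^-_{C_1R_1}P\subset qN^-_{C_1R_1+1}P\subset D_{R'}(\zeta_\gamma).\qquad∎$$

**Lemma 3 (covering).** *Let $R'$ be as in Lemma 2. Let $E\subset\operatorname{Con}_R$ be compact, let $O\supset E$ be open, and let $r_1>0$. There is a set $\Sigma'\subset\{\gamma\in\Sigma:r(\gamma)\ge r_1\}$ whose cores are pairwise disjoint, such that*
$$E\subset\bigcup_{\gamma\in\Sigma'}S_{R'}(\gamma)\subset O.$$

*Proof.* By (3), we may increase $r_1$ so that $r_1\ge r_0$ and so that every $S_{R'}(\gamma)$ meeting $E$, with $r(\gamma)\ge r_1$, lies in $O$. Consider the $\gamma\in\Sigma$ with $r(\gamma)\ge r_1$ and $S_R(\gamma)\cap E\ne\emptyset$. Their shadows $S_R(\gamma)$ cover $E$.

By (6), we can list them in nondecreasing order of $|\gamma|$. Keep an element if its core is disjoint from the cores of all elements already kept. Lemma 2 shows that the $R$-shadow of each discarded element lies in the $R'$-shadow of a kept one. ∎

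## 4. Measure rigidity

**Proposition 4.** *Let $\mu$ be a $\Gamma$-invariant ergodic Radon measure on $\mathcal H$ with $\mu(\operatorname{Con}_R\times\mathfrak a_\theta)>0$. Then $\mu$ is a multiple of $\mu_\nu$ for some conformal measure $\nu$.*

*Proof.* For $t\in\mathfrak a_\theta$, put $\mu_t(Y)=\mu(Y+t)$, where the translation is in the second coordinate. Each $\mu_t$ is invariant and ergodic, and $t\mapsto\mu_t$ is vaguely continuous. Thus
$$H=\{t:\mu_t\text{ is proportional to }\mu\}$$
is a closed subgroup.

If $H=\mathfrak a_\theta$, then $\mu_t=e^{\psi(t)}\mu$ for a linear form $\psi$. The measure $e^{-\psi(u)}\mu$ is then translation invariant, so $d\mu=c\,e^{\psi(u)}d\nu\,du$ for a probability measure $\nu$. Invariance under $\Gamma$ says exactly that $\nu$ is $\psi$-conformal.

Suppose therefore that $H\ne\mathfrak a_\theta$. By (F3), choose a loxodromic $\varphi\in\Gamma$ with $\sigma(\varphi,\varphi^+)\notin H$.

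**Step 1: finitely many moves.** Consider the compact set of triples $(s,\zeta,\eta)$ with $s\in F$, $\zeta\in s\overline V$ and $\eta\in D_{R'}(\zeta)$. We claim that for each triple there is $g\in\Gamma$ with
$$g\eta\in sU,\qquad \tau(g,\eta,\zeta):=\sigma(g,\eta)-b(g\eta,\zeta)+b(\eta,\zeta)\notin H. \tag{8}$$
Choose $f,f'\in\Gamma$ such that $f\eta$ is transverse to $\varphi^-$ and $f'\varphi^+\in sU$. Put $g_n=f'\varphi^nf$. Then $g_n\eta\to f'\varphi^+\in sU$, and the cocycle identity gives
$$\tau(g_{n+1},\eta,\zeta)-\tau(g_n,\eta,\zeta)\longrightarrow\sigma(\varphi,\varphi^+)\notin H.$$
Hence infinitely many $g_n$ satisfy (8).

The conditions (8) are open. By compactness, there are a finite set $F'\subset\Gamma$ and a compact set $B_0\subset\mathfrak a_\theta\setminus H$ such that we can always take $g\in F'$ and $\tau(g,\eta,\zeta)\in B_0$.

Write $\mathbb B_\varepsilon$ for the closed $\varepsilon$-ball about $0$ in $\mathfrak a_\theta$. Fix $\varepsilon>0$ such that $B=B_0+\mathbb B_{3\varepsilon}$ is disjoint from $H$. Put $C=\#F'$.

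**Step 2: a comparison inequality.** Let $J\subset\mathfrak a_\theta$ be a closed ball, and put $J'=J+B_0+\mathbb B_\varepsilon$. Let $\xi=\gamma\eta\in S_{R'}(\gamma)$, and take the element $g\in F'$ supplied for $(s_\gamma,\zeta_\gamma,\eta)$. Then $\gamma g\gamma^{-1}\xi\in I(\gamma)$. By (2),
$$\sigma(\gamma g\gamma^{-1},\xi)=\sigma(\gamma,g\eta)+\sigma(g,\eta)-\sigma(\gamma,\eta)=\tau(g,\eta,\zeta_\gamma)+O_{R'}(e^{-r(\gamma)}).$$
So, if $r(\gamma)$ is large, $S_{R'}(\gamma)\times J$ is covered by $C$ translates of $I(\gamma)\times J'$ under $\Gamma$. Therefore
$$\mu(S_{R'}(\gamma)\times J)\le C\mu(I(\gamma)\times J').$$
Summing over the family of Lemma 3 gives $\mu(E\times J)\le C\mu(O\times J')$, for compact $E\subset\operatorname{Con}_R$ and open $O\supset E$. By regularity,
$$\mu(E\times J)\le C\mu(E\times J')\quad\text{for every Borel }E\subset\operatorname{Con}_R. \tag{9}$$

**Step 3: averaging.** Disintegrate $\mu=\int\delta_\xi\otimes\mu^\xi\,d\lambda(\xi)$, where $\lambda$ is a finite measure on $\mathcal F$ and the $\mu^\xi$ are Radon measures on $\mathfrak a_\theta$. Apply (9) to the countably many balls with rational centre and radius. For $\lambda$-almost every $\xi\in\operatorname{Con}_R$ we get
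$$\mu^\xi(u+\mathbb B_\varepsilon)\le C\mu^\xi(u+B)\quad\text{for all }u.$$
For a compact $D\subset\mathfrak a_\theta$, the measure $\int_D\mu_t\,dt$ has density $\mu^\xi(u+D)$ with respect to $d\lambda(\xi)\,du$, by Fubini. Hence
$$\int_{\mathbb B_\varepsilon}\mu_t\,dt\le C\int_B\mu_t\,dt \tag{10}$$
on $\operatorname{Con}_R\times\mathfrak a_\theta$. Both sides are $\Gamma$-invariant. By ergodicity of $\mu$, both are carried by $(\Gamma\operatorname{Con}_R)\times\mathfrak a_\theta$. So (10) holds on all of $\mathcal H$.

**Step 4: extremality.** Let $0<\delta\le\varepsilon$. By (10), the average of $\mu_t$ over $\mathbb B_\delta$ has a bounded density with respect to $\int_B\mu_t\,dt$. We may take this density to be Borel and $\Gamma$-invariant. For each $t$, it is then constant $\mu_t$-almost everywhere. Therefore
$$\frac1{\operatorname{vol}\mathbb B_\delta}\int_{\mathbb B_\delta}\mu_t\,dt=\int_B\mu_t\,d\rho_\delta(t)$$
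for a positive measure $\rho_\delta$ on $B$.

Test this identity against a nonnegative $\phi\in C_c(\mathcal H)$ with $\mu_t(\phi)\ge1$ for all $t\in B$. This shows that the masses of the $\rho_\delta$ are bounded. Letting $\delta\to0$ along a subsequence gives
$$\mu=\int_B\mu_t\,d\rho(t)$$
for a nonzero positive measure $\rho$ on $B$.

Take $t_0\in\operatorname{supp}\rho$. The $\rho$-average of $\mu_t$ over any neighbourhood of $t_0$ is invariant and is bounded by a multiple of $\mu$. By ergodicity, it is proportional to $\mu$. Shrinking the neighbourhood shows that $\mu_{t_0}$ is proportional to $\mu$. Thus $t_0\in B\cap H$, a contradiction. ∎

## 5. Conformal measures and ergodicity

Let $\nu$ be $\psi$-conformal, and put $\omega(\gamma)=e^{-\psi(\kappa_\theta(\gamma))}$. By (2),
$$\nu(\gamma E)\asymp_R\omega(\gamma)\nu(E)\quad\text{for Borel }E\subset D_R(\zeta_\gamma). \tag{11}$$
By (F1), $\nu(sU)>0$ for all $s\in F$. Hence
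$$\nu(I(\gamma))\asymp\omega(\gamma)\asymp\nu(S_R(\gamma)), \tag{12}$$
with constants depending on $\nu$ and $R$.

**Proposition 5.** *Suppose $\nu(\operatorname{Con}_R)>0$. Then $\nu$ is of divergence type, is carried by $\Gamma\operatorname{Con}_R$, and is the only $\psi$-conformal measure. Moreover, $\mu_\nu$ is ergodic.*

*Proof.* Divergence follows from (12) and the Borel–Cantelli lemma.

Let $\nu'$ be any $\psi$-conformal measure. By (12), $\nu(S_{R'}(\gamma))\le C\nu'(I(\gamma))$. Lemma 3 and regularity give
$$\nu(E)\le C\nu'(E)\quad\text{for every Borel }E\subset\operatorname{Con}_R.$$
Let $Y\subset\Gamma\operatorname{Con}_R$ be invariant, with $\nu(Y)>0$. Then every $\psi$-conformal measure charges $Y$. In fact every such measure is carried by $Y$, since otherwise its normalized restriction to the complement would be $\psi$-conformal.

So $\nu$ is ergodic, and every $\psi$-conformal measure is carried by $\Gamma\operatorname{Con}_R$. In particular, $(\nu+\nu')/2$ satisfies the hypothesis of the proposition, and so is ergodic too. The density of $\nu$ with respect to it is invariant, hence constant. Thus $\nu=\nu'$.

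Finally, take an ergodic decomposition $\mu_\nu=\int\mu_j\,d\mathbb P(j)$ into invariant Radon measures. By Proposition 4, almost every $\mu_j$ is a multiple of $\mu_{\nu_j}$, for some $\psi_j$-conformal measure $\nu_j$. Evaluate the decomposition on $\mathcal F\times(\mathbb B_1+t)$. This gives a probability measure $\mathbb P'$, equivalent to $\mathbb P$, such that
$$\int e^{(\psi_j-\psi)(t)}d\mathbb P'(j)=1\quad\text{for all }t.$$
Adding the identities for $t$ and $-t$ shows that $\psi_j=\psi$ almost surely. By uniqueness, $\nu_j=\nu$. So $\mu_\nu$ is ergodic. ∎

**Proposition 6.** *In Setting I, every divergence-type conformal measure $\nu$ satisfies $\nu(\operatorname{Con}_{R_0})>0$.*

*Proof.* By compactness, choose $R$ so large that any two sets $D_R(\zeta)$ and $D_R(\zeta')$ intersect. Take $R'$ and $r_0$ from Lemma 2, and put $\Gamma^*=\{\gamma:r(\gamma)\ge r_0\}$.

Suppose that $\gamma,\gamma'\in\Gamma^*$ have intersecting cores and $|\gamma|\le|\gamma'|$. Put $h=\gamma^{-1}\gamma'$, and pick $\eta\in D_R(\zeta_{\gamma'})\cap D_R(\zeta_h)$. Lemma 2 gives $h\eta\in D_{R'}(\zeta_\gamma)$. Applying (2) to $\sigma(\gamma',\eta)=\sigma(\gamma,h\eta)+\sigma(h,\eta)$ yields
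$$\kappa_\theta(\gamma')=\kappa_\theta(\gamma)+\kappa_\theta(h)+O(1). \tag{13}$$

Set
$$Z(T)=\sum_{\gamma\in\Gamma,\ |\gamma|\le T}\omega(\gamma),\qquad\phi_T=\sum_{\gamma\in\Gamma^*,\ |\gamma|\le T}\mathbf 1_{I(\gamma)}.$$
For a suitable constant $C$,
$$\int\phi_T\,d\nu\gg Z(T-C),\qquad\int\phi_T^2\,d\nu\ll Z(T+C)^2.$$
The first estimate follows from (12) and (F4). The second follows from (12) and (13).

By (12), $\omega$ is bounded. So $Z$ grows at most exponentially, by (6). Hence $Z(T+C)/Z(T-C)$ is bounded along some sequence $T\to\infty$. Along this sequence, the Paley–Zygmund inequality bounds $\nu\{\phi_T\ge\frac12\int\phi_T\,d\nu\}$ away from zero. Since $Z(T)\to\infty$, the points lying in infinitely many cores $I(\gamma)$, $\gamma\in\Gamma^*$, form a set of positive measure.

Let $\xi$ be such a point, say $\xi\in I(\gamma_n)$ with distinct $\gamma_n\in\Gamma^*$. It remains to show that $r(\gamma_n)$ is unbounded. Put $\eta_n=\hat\gamma_n^{-1}\xi$. Fix $n$ and let $j\to\infty$. By Lemma 2, $(\hat\gamma_n^{-1}\hat\gamma_j,\eta_j)$ is eventually a return. Its Jacobian tends to zero, by (3) and (6). So the first alternative in (5) holds for large $j$, and
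$$\|d_{\eta_j}\hat\gamma_j\|\le\tfrac12\|d_{\eta_n}\hat\gamma_n\|.$$
Iterating and using (3), we get $r(\gamma_n)\to\infty$ along a subsequence. Thus $\xi\in\operatorname{Con}_{R_0}$. ∎

Lemma 1 and Propositions 4–6 together prove the following.

**Theorem 7.** *Suppose that $\Gamma$ has a north–south window for $\theta$. Then the invariant ergodic Radon measures on $\Lambda_\theta^c\times\mathfrak a_\theta$ are exactly the multiples of the $\mu_\nu$ with $\nu$ of divergence type. A conformal measure gives $\Lambda_\theta^c$ mass $1$ if it is of divergence type, and mass $0$ otherwise.*

### From $NM$ to $N$

We use the following consequence of the main theorem of Landesberg and Oh [LaO]: for any Zariski dense discrete $\Gamma$, each $P^\circ$-minimal subset of $\Gamma\backslash G$ contains a dense $N$-orbit.

**Proposition 8.** *Let $\theta=\Delta$.*

1. *If $\nu$ is conformal and $\nu(\operatorname{Con}_R)>0$, then the restriction of $m_\nu^{BR}$ to each $P^\circ$-minimal set is $N$-ergodic.*
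2. *Every $N$-invariant ergodic Radon measure that charges $\{\Gamma g:gP\in\operatorname{Con}_R\}$ is a multiple of such a restriction.*

*Proof.* (1) Equip $G/N$ with the $M$-invariant lift of $\mu_\nu$. Its support is the preimage of $\Lambda$. Let $\pi$ be an irreducible unitary representation of $M$ on $\mathbb C^d$. Consider the bounded measurable $\Gamma$-invariant maps $f:G/N\to\mathbb C^d$ with $f(xm)=\pi(m)^{-1}f(x)$ for $m\in M$, modulo null sets.

It suffices to show that each such $f$ has a continuous version on the support. Indeed, $f$ then defines a continuous $N$-invariant function on $\mathcal E$, which is constant on each $P^\circ$-minimal set by [LaO]. By the Peter–Weyl theorem, every bounded invariant function is then almost everywhere constant on each of these sets.

The pointwise inner product of two such maps is constant, because $\mu_\nu$ is ergodic. So these maps form a space of dimension at most $d$, on which $A$ acts unitarily. We may assume that $f$ is an eigenvector for $A$. Extending $\pi$ to $MA$ by a unitary character of $A$, we may then choose $f$ so that
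$$f(xz)=\pi(z)^{-1}f(x)\quad\text{for all }x\in G/N,\ z\in MA.$$

By Lusin's theorem, $f$ is continuous on the preimage of some compact $E\subset\operatorname{Con}_R$ with $\nu(E)>0$. Apply Lemma 3 with $\nu(O\setminus E)<1/n$ and $r_1=n$. The resulting cores are disjoint, lie in $O$, and have total measure $\gg\nu(E)$ by (12). Hence there are elements $\gamma_n=k_na_nl_n$ with $r(\gamma_n)\to\infty$ and
$$\nu(I(\gamma_n)\setminus E)/\nu(I(\gamma_n))\to0.$$
Pass to a subsequence with $s_{\gamma_n}=s$ and $l_n\to l$. By (11), $\nu(sU\setminus\gamma_n^{-1}E)\to0$.

Suppose that $y\in N^-$ and $l_n^{-1}yP\in sU\cap\gamma_n^{-1}E$. Then $y\in N^-_{R_0}$, and
$$f(l_n^{-1}yN)=\pi(a_n)^{-1}f(k_na_nya_n^{-1}N).$$
The points $k_na_nya_n^{-1}N$ lie in a fixed compact set over $E$, and their mutual distances tend to zero. By uniform continuity and unitarity, all the displayed values are within $o(1)$ of a single vector $e_n$. We may assume $e_n\to e_\infty$.

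Over $sU$, therefore, $f$ is the local limit in measure of the functions $l_n^{-1}yzN\mapsto\pi(z)^{-1}e_n$, where $y\in N^-$ and $z\in MA$. These converge pointwise to the continuous function $l^{-1}yzN\mapsto\pi(z)^{-1}e_\infty$. So $f$ has a continuous version over $sU$. The translates of $sU$ cover $\Lambda$, and the translated versions agree on overlaps within the support. This proves (1).

(2) Let $\mu$ be such a measure. The average $\int_M\mu\cdot m\,dm$ is an $NM$-invariant ergodic Radon measure. By Proposition 4, it is a multiple of some $m^{BR}_\nu$ with $\nu(\operatorname{Con}_R)>0$.

By ergodicity, $\mu$ is carried by a single $P^\circ$-minimal set $\mathcal E_0$. The average of $\mu\cdot m$ over a neighbourhood of $e$ in $M^\circ$ is $N$-invariant and is bounded by a multiple of $m^{BR}_\nu|_{\mathcal E_0}$. By (1), it is proportional to that measure. Shrinking the neighbourhood proves (2). ∎

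**Proof of Theorem C.** By Lemma 1, $\mathcal R_v$ is contained in a countable union of sets $\{\Gamma g:gP\in\operatorname{Con}_R(\Sigma)\}$, with $\Sigma$ as in Setting II. A measure on $\mathcal R_v$ charges one of them. Apply Propositions 8 and 5. ∎

## 6. Existence of north–south windows

Suppose that no north–south window exists. Shrink windows around any transverse pair $(\eta,\zeta)\in\Lambda_\theta\times\Lambda_\theta^-$. We obtain distinct $h_n\in\Gamma$ and pairs $(\eta_n,\zeta_n)$ with
$$(\eta_n,\zeta_n)\to(\eta,\zeta),\qquad h_n(\eta_n,\zeta_n)\to(\eta,\zeta),\qquad \|(d_{\eta_n}h_n)^{\pm1}\|>\tfrac12. \tag{14}$$

### 6.1 Transverse groups

**Proof of Theorem B.** By Theorem 7, it suffices to rule out (14). Put $\theta'=\theta\cup\mathrm i\theta$. The set $\Lambda_{\theta'}$ projects onto both $\Lambda_\theta$ and $\Lambda^-_\theta=\Lambda_{\mathrm i\theta}$. Choose lifts $\tilde\eta,\tilde\zeta\in\Lambda_{\theta'}$ of $\eta,\zeta$. They are distinct, because the two projections of a single flag are never transverse.

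Along a subsequence, $h_n$ has attracting and repelling flags $p^+,p^-\in\Lambda_{\theta'}$, in the sense of (F5). If $\tilde\eta\ne p^-$, these two flags are transverse, so $\|d_{\eta_n}h_n\|\to0$. If $\tilde\eta\neq p^+$, then likewise $\|d_{h_n\eta_n}(h_n^{-1})\|\to0$. Both contradict (14), so $p^+=p^-=\tilde\eta$.

Then $\tilde\zeta$ is transverse to $p^-$. By (F5) for $\mathrm i\theta$, the points $h_n\zeta_n$ converge to the projection of $\tilde\eta$. So $\eta$ and $\zeta$ are both projections of $\tilde\eta$, a contradiction. ∎

### 6.2 An extra Weyl symmetry

From now on $\theta=\Delta$. Let $W$ be the Weyl group and $w_0$ its longest element. Put
$$\Omega=\{g\in G:gP\in\Lambda,\ gP^-\in\Lambda^-\}.$$
This closed set is invariant under $\Gamma$ on the left, and under $MA$ and $w_0$ on the right.

**Proposition 9.** *If there is no north–south window, then $\Omega w=\Omega$ for some $w\in W\setminus\{e,w_0\}$.*

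*Proof.* Let $\varphi=gzg^{-1}\in\Gamma$ be loxodromic, with $z\in M\exp\lambda$ and $\lambda\in\operatorname{int}\mathfrak a^+$. Apply (14) at $(gP,gP^-)$. The stabilizer of $(eP,eP^-)$ is $MA$, so
$$h_n=c_nm_n\exp(v_n)q_n^{-1},\qquad c_n,q_n\to g,\quad m_n\in M,\quad v_n\in\mathfrak a.$$
Discreteness gives $\|v_n\|\to\infty$. Pass to a subsequence on which each root, evaluated at $v_n$, is bounded or tends to $+\infty$ or $-\infty$.

Replacing $h_n$ by $h_n^{-1}$ if necessary, some simple root $\beta$ has $\beta(v_n)\to+\infty$. Some simple root $\alpha$ has $\alpha(v_n)$ bounded above, since otherwise (F5) contradicts (14).

Choose integers $j_n\to\infty$ so slowly that $q_n':=\varphi^{j_n}q_nz^{-j_n}\to g$, and that $j_n=o(|\chi(v_n)|)$ for each root $\chi$ unbounded on $(v_n)$. Then
$$h_n\varphi^{-j_n}\in c_nM\exp(v_n')\,q_n'^{-1},\qquad v_n'=v_n-j_n\lambda.$$
Every root tends to $+\infty$ or $-\infty$ on $v'_n$. So $v_n'$ goes deep into a single chamber $w\mathfrak a^+$. Since $\beta(v_n')\to+\infty$ and $\alpha(v_n')\to-\infty$, we have $w\ne e,w_0$. By (F5), $gwP\in\Lambda$ and $gwP^-\in\Lambda^-$. That is, $gw\in\Omega$.

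By (F2), the elements $g$ just considered are dense in $\Omega$. Hence the finitely many closed sets $\Omega\cap\Omega w^{-1}$, $w\ne e,w_0$, cover $\Omega$. One of them has nonempty interior in $\Omega$. It is invariant under $\Gamma$ and $MA$.

Finally, $\Gamma$ acts topologically transitively on $\Lambda\times\Lambda^-$. To see this, let $U_1\times V_1$ and $U_2\times V_2$ be nonempty open subsets. By (F2), choose $\varphi$ with $\varphi^+\in U_2$ and $\varphi^-\in V_1$. By (F1), choose $x\in U_1$ transverse to $\varphi^-$ and $y\in V_2$ transverse to $\varphi^+$. For large $n$, the element $\varphi^n$ sends $(x,\varphi^{-n}y)\in U_1\times V_1$ into $U_2\times V_2$.

It follows that $\Omega w\subset\Omega$ for some $w\ne e,w_0$. Equality holds because $w$ has finite order. ∎

### 6.3 The symmetry forces reducibility

We use Bony's invariance theorem [Bo] in the following form. Let $Y$ be a closed subset of a manifold and $X$ a smooth vector field. Suppose that $df_x(X(x))=0$ whenever $f$ is smooth and $f|_Y$ has a local maximum at $x\in Y$. Then the flow of $X$ preserves $Y$.

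**Proposition 10.** *If $\Omega w=\Omega$ for some $w\ne e,w_0$, then $\Lambda$ is reducible.*

*Proof.* The existence of $w$ implies $\operatorname{rank}G\ge2$.

**A rational operation preserving $\Lambda$.** Put
$$N_1=N^-\cap wNw^{-1},\qquad N_2=N^-\cap wN^-w^{-1}.$$
Both groups are nontrivial and normalized by $MA$. Multiplication $N_1\times N_2\to N^-$ is an isomorphism of varieties. So, for $y,y'\in N^-$, the cosets $yN_1$ and $y'N_2$ meet in exactly one point $[y,y']$, which depends polynomially on $(y,y')$.

For $\zeta=gP^-$, let $\mathcal C_\zeta=gN^-P\subset\mathcal F$ be the set of flags transverse to $\zeta$. Define
$$\Phi_\zeta:\mathcal C_\zeta^2\to\mathcal C_\zeta,\qquad\Phi_\zeta(gyP,gy'P)=g[y,y']P.$$
This does not depend on the choice of $g$. It satisfies $\Phi_{g\zeta}(gx,gx')=g\Phi_\zeta(x,x')$ for all $g\in G$, and
$$\Phi_\zeta\big(\Phi_\zeta(x,x'),\Phi_\zeta(x',x)\big)=x. \tag{15}$$
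In particular, $(x,x')\mapsto(\Phi_\zeta(x,x'),\Phi_\zeta(x',x))$ is an involution of $\mathcal C_\zeta^2$.

We claim that
$$\zeta\in\Lambda^-,\quad x,x'\in\Lambda\cap\mathcal C_\zeta\quad\Longrightarrow\quad\Phi_\zeta(x,x')\in\Lambda. \tag{16}$$
Write $\zeta=gP^-$, $x=gyP$, $x'=gy'P$ and $y''=[y,y']$. Then $gy,gy'\in\Omega$, so $gyw,gy'w\in\Omega$. By the definition of $N_1$ and $N_2$,
$$gy''wP=gywP\in\Lambda,\qquad gy''wP^-=gy'wP^-\in\Lambda^-.$$
Thus $gy''w\in\Omega$, so $gy''\in\Omega$. This proves (16).

Fix $\zeta\in\Lambda^-$. Regard each $\Phi_{\zeta'}$ as a rational map $\mathcal F^2\dashrightarrow\mathcal F$. There are two cases.

**Case 1: $\Phi_{\zeta'}=\Phi_\zeta$ for all $\zeta'\in\Lambda^-$ near $\zeta$.** The stabilizer of $\Phi_\zeta$ in $G$ contains the minimal parabolic subgroup fixing $\zeta$, so it is parabolic. Its orbit through $\zeta$ is a closed subvariety containing a nonempty open subset of $\Lambda^-$. By (F1), the stabilizer is $G$. So $\Phi=\Phi_\zeta$ is $G$-equivariant and independent of $\zeta$.

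The derivative of $x\mapsto\Phi(x,eP)$ at $eP$ is the projection of $\mathfrak g/\mathfrak p\cong\mathfrak n_1\oplus\mathfrak n_2$ onto $\mathfrak n_2$. It commutes with $P$. Hence $\mathfrak p+\mathfrak n_1$ and $\mathfrak p+\mathfrak n_2$ are $\operatorname{ad}\mathfrak p$-invariant.

Let $\mathfrak g'$ be a simple ideal of $\mathfrak g$. Its lowest root space is killed by $\mathfrak n^-$, so it generates $\mathfrak g'$ under $\operatorname{ad}\mathfrak p$, by the Poincaré–Birkhoff–Witt theorem. This root space lies in one $\mathfrak n_i$. Therefore $\mathfrak g'\cap\mathfrak n^-\subset\mathfrak n_i$.

We obtain a nontrivial partition of the simple factors, and a splitting $\mathcal F=\mathcal F_1\times\mathcal F_2$ in which
$$\Phi((x_1,x_2),(x_1',x_2'))=(x_1',x_2).$$
By (F1), any two points of $\Lambda$ are transverse to a common point of $\Lambda^-$. So (16) shows that $\Lambda$ is a product. This is alternative (a).

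**Case 2: there are $\zeta_n\to\zeta$ in $\Lambda^-$ with $\Phi_{\zeta_n}\ne\Phi_\zeta$.** Write $\zeta_n=g_n\zeta$ with $g_n\to e$. Identify $\mathcal C_\zeta$ with $\mathbb R^d$ by exponential coordinates. The map
$$(g,x,x')\longmapsto g\,\Phi_\zeta(g^{-1}x,g^{-1}x')-\Phi_\zeta(x,x')$$
is regular on a Zariski open set containing $\{e\}\times\mathbb R^{2d}$. A real regular map can be written as $p/q$, with $p,q$ polynomial and $q$ nowhere zero on its domain [BCR, §3.2]. Here $p(e,\cdot,\cdot)=0$.

The polynomials $p(g_n,\cdot,\cdot)$ are nonzero and have bounded degree. Let $\varepsilon_n>0$ be the norm of the coefficient vector, so that $\varepsilon_n\to0$. Along a subsequence,
$$\varepsilon_n^{-1}(\Phi_{\zeta_n}-\Phi_\zeta)\longrightarrow \Psi \tag{17}$$
locally uniformly on $\mathbb R^{2d}$, where $\Psi$ is a nonzero regular map.

By the involution property and (F1), we can fix $x'\in\Lambda\cap\mathcal C_\zeta$ such that the regular vector field
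$$X(x)=\Psi\big(\Phi_\zeta(x,x'),\Phi_\zeta(x',x)\big)$$
on $\mathcal C_\zeta$ is not identically zero. For $x\in\Lambda\cap\mathcal C_\zeta$, equations (15) and (17) give
$$\Phi_{\zeta_n}\big(\Phi_\zeta(x,x'),\Phi_\zeta(x',x)\big)=x+\varepsilon_nX(x)+o(\varepsilon_n),$$
$$\Phi_{\zeta}\big(\Phi_{\zeta_n}(x,x'),\Phi_{\zeta_n}(x',x)\big)=x-\varepsilon_nX(x)+o(\varepsilon_n).$$
By (16), both points lie in $\Lambda$ for large $n$. Consequently $df_x(X(x))=0$ whenever $f$ is smooth and $f|_\Lambda$ has a local maximum at $x\in\Lambda\cap\mathcal C_\zeta$.

Now let $f|_\Lambda$ have a local maximum at an arbitrary $x\in\Lambda$. Applying the last statement to $f\circ g$ gives
$$df_x\big((g_*X)(x)\big)=0$$
for all $g\in\Gamma$ with $g^{-1}x\in\mathcal C_\zeta$. The left side is a regular function of $g$ on the Zariski open set $\{g\in G:g^{-1}x\in\mathcal C_\zeta\}$. Since $\Gamma$ is Zariski dense, it vanishes on that whole set. So $df_x$ annihilates
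$$\mathcal D_x=\operatorname{span}\{(g_*X)(x):g\in G,\ g^{-1}x\in\mathcal C_\zeta\}.$$

The spaces $\mathcal D_x$, $x\in\mathcal F$, form a nonzero $G$-invariant subbundle of $T\mathcal F$. By Bony's theorem, $\Lambda$ is preserved by the flow of every smooth section of $\mathcal D$.

The orbits of the group generated by these flows form a $G$-invariant partition of $\mathcal F$ into sets with more than one point. The part containing $eP$ is $Q/P$, where $Q\supsetneq P$ is its stabilizer in $G$. The subgroup $Q$ is parabolic because it contains $P$. Thus $\Lambda$ is a union of fibres of $G/P\to G/Q$. This is alternative (b). ∎

**Proof of Theorem A.** If $\Lambda$ is irreducible, Propositions 9 and 10 give a north–south window. Theorem 7 proves (1), and Propositions 6 and 8 then prove (2).

Let $G=\mathrm{SL}_3(\mathbb R)$, and suppose there is no north–south window. By Proposition 9, the stabilizer of $\Omega$ in $W=S_3$ strictly contains $\{e,w_0\}$, so it is $W$. By Proposition 10, alternative (b) holds for some $Q$, since $G$ is simple. Then $\Omega$ is right invariant under $Q\cap N^-$, which contains a root subgroup. The $W$-conjugates of that subgroup generate $G$. Hence $\Omega=G$ and $\Lambda=\mathcal F$. ∎
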